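# Epsilon numbers and the partition problem for countable ordinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the infinite countable ordinals $\alpha$ that satisfy $\alpha\to(\alpha,m)^2$ for every finite $m$. They are $\omega$, $\omega^2$, $\omega^\omega$ and the epsilon numbers. For epsilon numbers we prove the topological form of the relation, which answers a question of Caicedo and Hilton. We also decide uncountably many of the open cases of Erdős's problem on $\alpha\to(\alpha,3)^2$, including all those below $\varepsilon_0$ except $\omega^{\omega^3}$.

## 1. Introduction

The relation $\alpha\to(\alpha,m)^2$ says that every $K_m$-free graph on the ordinal $\alpha$ has an independent set of order type $\alpha$. The relation $\alpha\to_{\rm top}(\alpha,m)^2$ asks for an independent set homeomorphic to $\alpha$.

An ordinal is *indecomposable* if it is a power of $\omega$, and $\varepsilon$ is an *epsilon number* if $\omega^\varepsilon=\varepsilon$. Every $\beta>0$ is uniquely a finite nonincreasing sum of indecomposable ordinals, which we call its *terms*.

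The problem of deciding which countable ordinals satisfy these relations goes back to the 1950s. Erdős offered 1000 dollars for the case $m=3$. The best previous results for infinite countable $\alpha$ are as follows; see [10] for a survey.

* **(K1)** The ordinals $\omega,\omega^2,\omega^\omega$ satisfy $\alpha\to(\alpha,m)^2$ for all finite $m$ (Ramsey; Specker [14]; Chang [2], Milner, and Larson [11]).
* **(K2)** If $\alpha\to(\alpha,3)^2$, then $\alpha=\omega^2$ or $\alpha=\omega^{\omega^\beta}$ for some $\beta$ (Specker; Galvin and Larson [9]).
* **(K3)** If $\alpha=\omega^{\omega^\beta}$ and $\beta$ has at least two terms, then $\alpha\not\to(\alpha,5)^2$ (Darby, Schipperus, Larson; see [10, Theorem 9.9]). That theorem also records a negative result of Darby [3] for $\beta=\omega^{\gamma+1}$ and large $m$.
* **(K4)** For $\alpha=\omega^{\omega^\beta}$, the relation $\alpha\to(\alpha,3)^2$ holds if $\beta$ has one or two terms, and fails if $\beta$ has at least four (Schipperus [13]). The case of three terms was left open.

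To my knowledge, no countable ordinal above $\omega^\omega$ was known to satisfy the relation for all $m$. Caicedo and Hilton [1, Question 11.2] asked whether any countable $\alpha>\omega$ satisfies $\alpha\to_{\rm top}(\alpha,3)^2$. Duman, Gönül, Kaya, Saxena and Tamer [6] recently strengthened the necessary conditions, and report the question as open.

We prove three theorems.

**Theorem 1.** For every countable epsilon number $\varepsilon$ and every finite $m$,
$$\varepsilon\to_{\rm top}(\varepsilon,m)^2\qquad\text{and}\qquad\varepsilon\to(\varepsilon,m)^2.$$

This answers the question of Caicedo and Hilton.

**Theorem 2.** There is an absolute constant $M$ such that the following are equivalent for every infinite countable ordinal $\alpha$.

1. $\alpha\to(\alpha,m)^2$ for all finite $m$.
2. $\alpha\to(\alpha,M)^2$.
3. $\alpha$ is $\omega$, $\omega^2$, $\omega^\omega$ or an epsilon number.

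**Theorem 3.** Let $\beta=\beta_1+\beta_2+\beta_3$ be a countable ordinal with three terms. If $\beta_1$ is infinite and is not an epsilon number, then $\omega^{\omega^\beta}\not\to(\omega^{\omega^\beta},3)^2$.

Theorem 2 solves the problem completely for every $m\ge M$. Theorem 3 does not finish the case $m=3$. It leaves $\beta=3$, and the three-term ordinals whose first term is an epsilon number.

**Method.** Dobrinen and Navarro Flores [5] compute the Ramsey degrees for pairs of the ultrafilters forced by $\mathcal P(\omega^k)/\mathrm{Fin}^{\otimes k}$ in two steps. They thin a positive set to a tree on which the colour of a pair depends only on how its two sequences interlace. They then show that each interlacing type occurs in every such tree.

We carry out both steps at infinite rank. At an epsilon number, thinning erases everything about a short pair except its number of alternations. At the other ordinals we consider, some additional information survives every thinning, and we use it to exclude cliques.

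Interlacing graphs go back to Specker, and the idea of recording the levels of the interlaced pieces is due to Darby and Schipperus. Lemma 3.1 adapts the Erdős–Rado end-homogeneity argument. Lemma 3.2 is a form of the topological Erdős–Milner theorem of [1], which extends [8].

## 2. Trees and heights

Fix an infinite countable indecomposable ordinal $\xi$. For $0<\eta\le\xi$, fix a nondecreasing sequence of ordinals $\eta[n]<\eta$ with $\sup_n(\eta[n]+1)=\eta$.

We define a tree $T$ of finite subsets of $\mathbb N$, called *nodes*, together with a function $\rho$. The root is $\emptyset$, and $\rho(\emptyset)=\xi$. If $s\in T$, $\rho(s)>0$, and $n$ exceeds all entries of $s$, then $s\cup\{n\}\in T$ and $\rho(s\cup\{n\})=\rho(s)[n]$.

The *leaves* are the nodes with $\rho=0$. By induction, the leaves extending $s$ have lexicographic order type $\omega^{\rho(s)}$. Extension always means end-extension. For $S\subseteq T$, write $S^+=S\setminus\{\emptyset\}$.

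Give $T$ the topology inherited from $2^{\mathbb N}$. It is compact, since it has no infinite branch. A basic neighbourhood $U(s,N)$ consists of $s$ and those extensions of $s$ whose new entries all exceed $N$. Thus $s$ is a limit point of $D$ exactly when it has proper extensions in $D$ whose new entries are all arbitrarily large. We then say that $s$ has *late extensions* in $D$.

For $s\in D\subseteq T$, let $r_D(s)$ be the Cantor–Bendixson rank of $s$ in the space $D$. The *height* of $D$ is
$$h(D)=\sup\{r_D(s)+1:s\in D\}.$$
Ranks are monotone in $D$ and depend only on a neighbourhood of the point. Induction gives the following principle.

$(*)$ Let $g$ be an ordinal-valued function on $D$. If every $s\in D$ has a neighbourhood in which $g(t)<g(s)$ for all other $t\in D$, then $r_D\le g$.

In particular $r_T\le\rho$, and equality follows by induction. By the Mazurkiewicz–Sierpiński theorem [12], a countable compact metrizable space whose maximal rank $\xi$ is attained at exactly one point is homeomorphic to $\omega^\xi+1$. Hence $T^+$ is homeomorphic to $\omega^\xi$.

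**Lemma 2.1.**

(a) $h(A\cup B)\le(h(A)\oplus h(B))+1$, where $\oplus$ is the natural sum. In particular, a union of two sets of height less than $\omega^\gamma$ has height less than $\omega^\gamma$.

(b) Suppose that $f$ maps $D$ into an ordinal $\mu$ and does not increase along extensions. If its fibres have height at most $\zeta$, then $h(D)\le\zeta\cdot\mu$.

*Proof.* (a) Put $e_A(s)=\min_N h(A\cap U(s,N))$. For $t\ne s$ close enough to $s$ we have $e_A(t)\le e_A(s)$, and the inequality is strict if $s\in A$. Apply $(*)$ to $e_A\oplus e_B$.

(b) Apply $(*)$ to $g(s)=\zeta\cdot f(s)+r_F(s)$, where $F$ is the fibre containing $s$. ∎

Call $D\subseteq T^+$ *large* if $h(D)=\xi$, and *small* otherwise. A finite union of small sets is small. For each $N$, the nodes with minimum at most $N$ form a small set.

**Lemma 2.2.** If a set $H$ of leaves has order type $\omega^\xi$, then the set $\widehat H$ of nonempty initial segments of its members is large.

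*Proof.* Let $H_s$ be the set of members of $H$ extending $s$. We show by induction on $\rho(s)$, for $s\ne\emptyset$, that if $H_s$ has type at least $\omega^\eta$, then $s$ or one of its extensions has rank at least $\eta$ in $\widehat H$.

This is clear for $\eta=0$. It follows by induction if some $H_{s\cup\{n\}}$ has type at least $\omega^\eta$. Otherwise, for each $\zeta<\eta$, infinitely many of these sets have type at least $\omega^\zeta$, since their sum has type at least $\omega^\eta$. So $s$ is a limit of points of rank at least $\zeta$ for each $\zeta<\eta$, as required.

Finally, for each $\eta<\xi$, some $H_{\{n\}}$ has type at least $\omega^\eta$. ∎

A *pair* will mean an unordered pair $P=\{s,t\}$ of disjoint nodes; either or both may be empty. Its *pieces* are the maximal intervals of the ordered set $s\cup t$ that lie in just one of the two nodes. Let $|P|$ be the number of pieces. For $r\le|P|$, the *truncation* $P^{-r}$ is obtained by deleting the last $r$ pieces.

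## 3. Proof of Theorem 1

In this section $\xi=\varepsilon$ is an epsilon number, so $T^+$ is homeomorphic to $\varepsilon$.

### Skeletons

A *skeleton* with root $d_0$ is a set $S=\{d_0,d_1,\dots\}\subseteq T$ with the following two properties.

* For $k>0$ we have $d_k=d_i\cup b_k$ for some $i<k$, where $b_k$ is nonempty and lies above all entries of $d_0,\dots,d_{k-1}$. We call $d_k$ a *child* of $d_i$.
* A node that has a child has infinitely many children.

Suppose that the root is $\emptyset$. Each node is then the union of the sets $b_k$ along its chain of ancestors. So nodes with different minima are disjoint, and truncations of pairs in $S$ are again pairs in $S$.

Moreover, $S$ is closed. Indeed, if $t\notin S$ has an extension in $S$, then $t$ ends strictly inside some $b_k$, and this determines the next entry of every such extension. Consequently, if $S^+$ is large, then $S^+$ is homeomorphic to $\varepsilon$, by the Mazurkiewicz–Sierpiński theorem.

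**Lemma 3.1.** Let $\gamma$ and $\eta>0$ be countable ordinals, let $D\subseteq T$, and suppose that
$$h\big((D\cap U(d_0,N))\setminus\{d_0\}\big)\ge\omega^{\gamma+\eta}\quad\text{for all }N.$$
For every $c:T\times T\to\{0,1\}$ there is a skeleton $S\subseteq D\cup\{d_0\}$ with root $d_0$ such that $r_S(d_0)\ge\eta$ and the following holds.

Whenever $i\le j$ and $d_i$ has children, there is a set $R_{ij}\subseteq D$ of height at least $\omega^\gamma$ on which $c(d_j,\cdot)$ is constant. This set contains every child $d_k$ of $d_i$ with $k>j$, together with all descendants of these children.

*Proof.* Call $R$ *$\zeta$-thick at $s$* if its intersection with every punctured neighbourhood of $s$ has height at least $\omega^{\gamma+\zeta}$. By Lemma 2.1(a), when such a set is split in two, one part is still $\zeta$-thick at $s$.

We create the nodes one at a time. Each $d_i$ receives a label $\eta_i$. If $\eta_i>0$, it also receives a *reservoir*, which is a subset of $D$ that is $\eta_i$-thick at $d_i$. The root has label $\eta$ and reservoir $D$.

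Immediately after creating $d_j$, including when $j=0$, shrink every existing reservoir so that it stays thick and $c(d_j,\cdot)$ is constant on it. Let $R_{ij}$ be the reservoir of $d_i$ at that moment.

To create a child of $d_i$ with a label $\zeta<\eta_i$, let $R$ be the current reservoir of $d_i$, and let $N$ exceed all entries used so far. Choose $d\in R\cap U(d_i,N)$, different from $d_i$, with $r_R(d)\ge\omega^{\gamma+\zeta}$. Then $R$ is $\zeta$-thick at $d$, and serves as its initial reservoir.

Arrange that each task $(i,\zeta)$ with $\zeta<\eta_i$ is performed infinitely often. Induction on the labels gives $r_S(d_i)\ge\eta_i$. The assertion about $R_{ij}$ holds because reservoirs are inherited by children and only ever shrink. ∎

**Lemma 3.2.** For $m\ge2$ and $0<\eta<\varepsilon$ there is $\gamma<\varepsilon$ with the following property. Every $K_m$-free graph on a set $D\subseteq T$ of height at least $\omega^\gamma$ has an independent set of height greater than $\eta$.

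*Proof.* For $m=2$ take $\gamma=\eta+1$. Suppose that $\gamma$ works for $m$. We show that $\gamma+\eta+1$ works for $m+1$.

The neighbours of any vertex span a $K_m$-free graph, so we may assume that they always form a set of height less than $\omega^\gamma$. Choose $d_0\in D$ of rank at least $\omega^{\gamma+\eta}$, and apply Lemma 3.1 to the adjacency function.

For $j<k$, let $d_i$ be the last ancestor of $d_k$ with $i\le j$. Then $d_k\in R_{ij}$. This set is too high to consist of neighbours of $d_j$, so it contains none. Thus the skeleton is independent. ∎

**Lemma 3.3.** Let $D$ be large, let $K$ be finite, and let $c$ be a two-colouring of pairs. There is a skeleton $S$ with root $\emptyset$ such that $S^+$ is a large subset of $D$ and, for all pairs $P,Q$ in $S$ and all $r\le K$,
$$P^{-r}=Q^{-r}\quad\Longrightarrow\quad c(P)=c(Q).$$
In particular, for each $k\le K$, all pairs in $S$ with $k$ pieces have the same colour.

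*Proof.* Since $\omega^\varepsilon=\varepsilon$, Lemma 3.1 applies with $d_0=\emptyset$, $\gamma=0$ and $\eta=\varepsilon$. Here we extend $c$ arbitrarily to nodes that intersect. The resulting $S^+$ is large.

Let $P$ be a pair in $S$ with $P^{-1}=\{d_i,d_j\}$, where $i\le j$. Then $P=\{d_j,s\}$, where $s$ is a child $d_k$ of $d_i$ with $k>j$, or a descendant of such a child. So $s\in R_{ij}$. It follows that $c(P)=c'(P^{-1})$ for some two-colouring $c'$.

Repeat the argument with $c'$ inside $S^+$, and continue for $K$ steps in all. The last skeleton is closed under truncation of pairs, so it has the required property. ∎

### Building cliques

**Proposition 3.4.** Let $G$ be a graph on a large set, in which adjacent nodes have different minima. If $G$ has no large independent set, then it contains $K_m$ for every $m\ge2$.

*Proof.* By passing to a skeleton, we may assume that adjacent nodes are disjoint. Put $L=\binom m2$ and $K=2L+4$. Call an edge *long* if it has more than $K$ pieces.

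We build nodes $x_1,\dots,x_m$ by successive extensions, starting from empty nodes. An *upward round* extends $x_1,\dots,x_m$ in this order, each by entries larger than all entries used before. A *downward round* does the same in the reverse order.

*Case 1: some large set contains no long edge.* Apply Lemma 3.3 to adjacency inside this set, obtaining $S$. Some edge in $S$ has $k$ pieces, where $2\le k\le K$. Hence every pair in $S$ with $k$ pieces is an edge.

Inside $S$, perform $\lfloor k/2\rfloor$ upward rounds, followed by one downward round if $k$ is odd. This is possible because a node of rank greater than $r$ has late extensions of rank at least $r$. Any two of the resulting nodes form a pair with exactly $k$ pieces.

*Case 2: every large set contains a long edge.* After passing to a large subset, we can fix a parity such that every large subset contains a long edge whose number of pieces has that parity. Call these edges *good*.

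Use Lemma 3.3 to choose skeletons $S_0\supseteq S_1\supseteq\dots\supseteq S_L$. For $S_0$, colour pairs by adjacency. For $S_{e+1}$, colour a pair according to whether it is a truncation of a good edge in $S_e$. The skeleton $S_{e+1}$ itself contains a good edge and all its truncations. Therefore:

$(\dagger)$ Every pair in $S_{e+1}$ with at most $K$ pieces is a truncation of a good edge in $S_e$.

Fix the following schedule in advance.

1. Perform an upward round, choosing non-isolated nodes of $S_L$.
2. Perform steps numbered $e=L-1,\dots,0$, one for each two-element set of indices $\{a,b\}$. The step for $\{a,b\}$ properly extends both $x_a$ and $x_b$, using entries larger than all those used before the step. It changes no other node. After step $e$, all $m$ nodes will be non-isolated in $S_e$.
3. Perform a final round in $S_0$. It is upward if good edges have an even number of pieces, and downward otherwise.

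We describe step $e$, devoted to $a<b$. At this time $\{x_a,x_b\}$ has at most $L+1$ pieces, since each earlier step added at most one. Take the node that does not contain the largest entry of this pair, and extend it in $S_{e+1}$ by entries larger than everything used so far. This gives a pair $P$ with $|P|\le L+2$. By $(\dagger)$, $P$ is a truncation of a good edge $Q$ in $S_e$.

Every later step involves at most one of $a,b$. So the schedule determines the order of all future extensions of $x_a$ and $x_b$, as a word $w$ in the letters $a,b$. Let $r$ be the number of maximal constant runs in $w$. Then $2\le r\le L+1$.

Replace $x_a,x_b$ by the corresponding nodes of $Q^{-r}$. Since $|Q|-r>|P|$, both nodes have been properly extended in this step, and all their new entries exceed those used before it. Since $r\ge2$, both have children in $S_e$, so they are non-isolated there. This completes the step.

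It remains to check that the final pair $Q_*=\{x_a,x_b\}$ is an edge. By the choice of the final round, the last piece of $Q$ belongs to the node named by the last letter of $w$. Counting backwards, the first of the $r$ deleted pieces belongs to the node named by the first letter of $w$. The later extensions therefore add exactly $r$ pieces and leave the earlier pieces unchanged. Thus $Q_*^{-r}=Q^{-r}$. Both pairs lie in $S_0$, so $Q_*$ is an edge. ∎

*Proof of Theorem 1.* Let $G$ be a $K_m$-free graph on $T^+$. By Lemma 3.2, there are $n_0<n_1<\cdots$ and independent sets $D_k$ of nodes with minimum $n_k$, whose heights are cofinal in $\varepsilon$. Their union is large, and adjacent nodes in it have different minima.

Proposition 3.4 gives a large independent set. By Lemma 3.3, this contains a large set of the form $S^+$, which is homeomorphic to $\varepsilon$. This proves the topological relation.

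For $X\subseteq\varepsilon$, the order isomorphism from the subspace $X$ onto its order type is continuous and injective, so it does not lower ranks. Every ordinal below $\varepsilon$ has height below $\varepsilon$. Hence a subset of $\varepsilon$ that is homeomorphic to $\varepsilon$ has order type $\varepsilon$. ∎

## 4. Patterns that survive thinning

From now on $\xi=\omega^\beta$ with $\beta$ infinite, so the leaves have order type $\omega^{\omega^\beta}$.

**Levels.** Define $q_\gamma(s)$ by $\rho(s)=\omega^\gamma q_\gamma(s)+\nu$, where $\nu<\omega^\gamma$. A *$\gamma$-block* is a fibre of $q_\gamma$ in $T^+$. By $(*)$, it has height at most $\omega^\gamma$.

If $t$ properly extends $s$, let $\lambda(s,t)$ be the largest exponent at which the Cantor normal forms of $\rho(s)$ and $\rho(t)$ differ. Then
$$\lambda(s,t)<\gamma\iff q_\gamma(s)=q_\gamma(t).$$
Since $\rho(t)<\rho(s)$, the exponent $\lambda(s,t)$ occurs in $\rho(s)$. So for fixed $s$ it takes only finitely many values.

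The *level* of an entry $n$ of a node $x$ is $\lambda(x\cap[0,n),\,x\cap[0,n])$. It does not change when $x$ is extended. The level of a nonempty subset of $x$ is the largest level of its entries. Thus $t\setminus s$ has level $\lambda(s,t)$.

Order the entries of $x$ linearly by *weight*: an entry of higher level is heavier, and among entries of equal level the earlier one is heavier. For nonempty $A,B\subseteq x$, define $A\prec B$ and $A\preceq B$ by comparing the weights of their heaviest entries. Note that $A\subseteq B$ implies $A\preceq B$.

**Shapes.** There is an empty shape, of length $0$. Shapes $\sigma_1,\sigma_2$ of lengths $a,b$ give a shape $\sigma_1\bullet\sigma_2$ of length $a+b+1$. Consecutive segments $A_1,\dots,A_{a+b+1}$ of a node have this shape if the first $a$ have shape $\sigma_1$, the last $b$ have shape $\sigma_2$, and $A_{a+1}$ is heavier than all the others.

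Increasing and decreasing sequences of any fixed length are described by shapes. So are $A_2\prec A_1\prec A_3$ and $A_2\prec A_3\prec A_1$.

**Tasks.** A *task* $\tau$ specifies a number $k$ of successive proper extensions, called *moves*, and a condition on the $k$ segments that they add. Every shape is a task.

Let $\partial_\tau D$ be the set of $s\in D$ from which the task can be carried out within $D$, even when an opponent prescribes a lower bound for the new entries before each move. The operator $\partial_\tau$ is monotone and $\partial_\tau D\subseteq D$. Hence
$$\partial_\tau(D\setminus\partial_\tau D)=\emptyset.\tag{1}$$

**Lemma 4.1.** Let $\delta\le\beta$ be infinite and indecomposable. For every shape $\sigma$ there is a finite $n$ such that, if $D$ lies in one $\delta$-block and $\partial_\sigma D=\emptyset$, then $h(D)<\delta^n$.

*Proof.* For the empty shape, $D$ is empty. Let $\sigma=\sigma_1\bullet\sigma_2$, let $n$ work for both $\sigma_1$ and $\sigma_2$, and put $\theta=\delta^{n+2}$. We prove the following by induction on $\gamma\le\delta$:

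> If $D$ lies in one $\gamma$-block and $\partial_\sigma D=\emptyset$, then $h(D)<\theta\cdot(\gamma+1)$.

Taking $\gamma=\delta$ then shows that $n+4$ works for $\sigma$.

If $\gamma=0$, then $D$ is discrete. Suppose that $\gamma$ is a limit. For $s\in D$ there are only finitely many values $\lambda(s,t)$, so a neighbourhood of $s$ in $D$ lies in a $\gamma'$-block for some $\gamma'<\gamma$. Thus $h(D)\le\theta\cdot\gamma$.

Now let $D$ lie in a $(\gamma+1)$-block. Put $E=\partial_{\sigma_2}D$, and let $F$ be the set of $s\in E$ that have late extensions $t\in E$ with $\lambda(s,t)=\gamma$. We bound the heights of three sets.

* By (1), $h(D\setminus E)<\delta^n$.
* Each point of $E\setminus F$ has a neighbourhood in $E$ lying in one $\gamma$-block. By induction, $h(E\setminus F)\le\theta\cdot(\gamma+1)$.
* For every $\gamma$-block $J$ we have $\partial_{\sigma_1}(F\cap J)=\emptyset$. Otherwise we could carry out $\sigma_1$ in $F\cap J$ at levels below $\gamma$, move into $E$ at level $\gamma$, and then carry out $\sigma_2$ in $D$ at levels at most $\gamma$. By the rule for ties, this would carry out $\sigma$. So $h(F\cap J)<\delta^n$. Applying Lemma 2.1(b) to the coefficient of $\omega^\gamma$ in $\rho$ gives $h(F)\le\delta^n\cdot\omega<\theta$.

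Since $\theta$ is infinite and indecomposable, Lemma 2.1(a) gives $h(D)<\theta\cdot(\gamma+2)$. ∎

Write $\delta=\omega^\kappa$. If $\delta$ is not an epsilon number, then $\kappa<\delta$, and so
$$\delta^n=\omega^{\kappa\cdot n}\quad\text{with}\quad\kappa\cdot n<\delta.\tag{2}$$
This is the only way in which that hypothesis will be used.

## 5. Proof of Theorem 2

Condition 3 implies condition 1 by (K1) and Theorem 1, and condition 1 implies condition 2. We take $M\ge5$. By (K2) and (K3), it remains to prove
$$\omega^{\omega^\beta}\not\to(\omega^{\omega^\beta},M)^2$$
when $\beta$ is infinite, indecomposable and not an epsilon number.

Join two leaves $x,y$ if they are disjoint and their pieces are
$$A_0<B_0<A_1<B_1<\dots<A_5<B_5<A_6,$$
with $A_i\subseteq x$ and $B_i\subseteq y$, where
$$A_1\prec A_2\prec A_3\prec A_4\prec A_5,\qquad B_1\succ B_2\succ B_3\succ B_4.$$

**Every set $H$ of leaves of full order type contains an edge.** Let $D$ be the set of non-isolated points of $\widehat H$. It is large by Lemma 2.2, and each of its members has late extensions in $H$.

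The set $T^+$ is a single $\beta$-block. By (1), (2) and Lemma 4.1, $D\setminus\partial_\sigma D$ is small for every shape $\sigma$. So $\partial_\sigma D$ is large, and contains nodes with arbitrarily large minima.

Choose a node $A_0$ from which five moves of increasing weight can be made in $D$. Choose a node $B_0>A_0$ from which four moves of decreasing weight can be made in $D$. Make these moves alternately. Then extend the second node to a member of $H$, and finally do the same for the first, always using entries above all previous ones. This produces an edge.

**The cliques have bounded size.** We use the theorem of Davenport and Schinzel [4]. Fix $d$, and consider sequences on $n$ symbols with no equal adjacent terms and no alternating subsequence $abab\ldots$ of length $d$. Their length is $O(n^{1+c})$ for every $c>0$.

Let $x_1,\dots,x_n$ be a clique, listed by increasing minima. List the entries of their union in increasing order, replace each entry of $x_j$ by $j$, and contract consecutive repetitions. The resulting sequence has no alternation of length $14$. Let $r_j$ be the number of occurrences of $j$. Then $x_j$ has $r_j-1$ gaps that contain entries of other members of the clique. Each $x_i$ with $i<j$ meets exactly five of these gaps.

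We claim that different indices $i<j$ give different sets of five gaps. Suppose instead that $x=x_i$ and $y=x_{i'}$, with $i<i'<j$, both meet the gaps $g_1<\dots<g_5$. Put $C_k=y\cap g_k$. Since $\{y,x_j\}$ is an edge, $C_1\prec\dots\prec C_5$, and $y$ also has entries before $g_1$ and after $g_5$.

Let $B$ and $B'$ be the pieces of the pair $\{x,y\}$ that contain the heaviest entries of $C_2$ and $C_4$. Since $x$ meets $g_1$, $g_3$ and $g_5$, we have $B<B'$, and neither is the first or last piece of $y$. Hence $B\succ B'$. But $B\subseteq C_1\cup C_2\cup C_3$, so $B\prec C_4\preceq B'$. This contradiction proves the claim.

It follows that $j-1\le r_j^5$. The sequence therefore has length at least $\sum_{j\le n}(j-1)^{1/5}$, which has order $n^{6/5}$. By the Davenport–Schinzel theorem, $n$ is bounded by an absolute constant. Any $M\ge5$ above this constant works. ∎

## 6. Proof of Theorem 3

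Let $\beta=\beta_1+\beta_2+\beta_3$ be as in the theorem. Call a level *low* if it is below $\beta_1$, *high* if it is at least $\beta_1+\beta_2$, and *middle* otherwise. We use the same words for entries, pieces and moves. The first entry of any node has level $\beta$, so it is high.

**Lemma 6.1.** Let the task $\tau$ be one high move, one middle move, or a sequence of low moves of a given shape. If $D$ is large, then so is $\partial_\tau D$.

*Proof.* By (1), it suffices to show that any $Z\subseteq T^+$ with $\partial_\tau Z=\emptyset$ is small.

For a high move, each point of $Z$ has a neighbourhood in $Z$ lying in one $(\beta_1+\beta_2)$-block. So $h(Z)\le\omega^{\beta_1+\beta_2}<\omega^\beta$.

For a middle move, the part of $Z$ in any $(\beta_1+\beta_2)$-block lies locally in a $\beta_1$-block, so it has height at most $\omega^{\beta_1}$. Lemma 2.1(b), applied to $q_{\beta_1+\beta_2}$, gives $h(Z)\le\omega^{\beta_1+\beta_3}$. This is less than $\omega^\beta$, because $\beta_3\le\beta_2<\beta_2+\beta_3$.

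For low moves, Lemma 4.1 and (2) give a single $\kappa<\beta_1$ such that the part of $Z$ in each $\beta_1$-block has height at most $\omega^\kappa$. So $h(Z)\le\omega^{\kappa+\beta_2+\beta_3}$. The exponent is less than $\beta_1$ if $\beta_2<\beta_1$, and equals $\beta_1+\beta_3$ otherwise. In both cases it is less than $\beta$. ∎

**The graph.** Consider disjoint leaves $x,y$ with $\min x<\min y$ and exactly $21$ pieces. Denote the pieces by
$$xy_{-1}<xy_0<xy_1<\dots<xy_{19}.$$
The odd pieces lie in $x$ and the even pieces lie in $y$. Join $x$ to $y$ if all the following conditions hold.

* Pieces $-1,0,9,18,19$ are high, pieces $2,7,11,16$ are middle, and all other pieces are low.
* $xy_3\prec xy_1\prec xy_5$ and $xy_{15}\prec xy_{17}\prec xy_{13}$.
* $xy_4\prec xy_6\prec xy_8$ and $xy_{14}\prec xy_{12}\prec xy_{10}$.

These conditions are invariant under the reflection $i\mapsto18-i$.

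**Every set $H$ of leaves of full order type contains an edge.** After its first piece, $x$ must carry out the following tasks: a low shape, a middle move, a high move, a middle move, a low shape, and a high move. After its first piece, $y$ must carry out a middle move, two low shapes, a middle move, and a high move. Each of these shapes has length three.

Apply Lemma 6.1 repeatedly to $\widehat H$, going through each list backwards. This gives two large sets of possible first pieces. Choose the first pieces in the right order and make the moves alternately. Immediately after the last move of each node, extend it to a member of $H$. Its last piece remains high, so we obtain an edge.

**There is no triangle.** Suppose that $x,y,z$ form a triangle, with $\min x<\min y<\min z$. Then $\max z<\max y<\max x$. Let $J$ be the open interval from $\min z$ to $\max z$. Entries of $x$ in $J$ lie in pieces numbered $1$ to $17$ in both $\{x,y\}$ and $\{x,z\}$.

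Choose high entries $u\in xz_9$ and $v\in yz_9$. Both lie in $J$. Necessarily $u\in xy_9$ and $v\in xy_0\cup xy_{18}$. The argument below uses only the listed conditions, with the levels and weights held fixed. So, reversing the order of the entries if necessary, we may assume that $v\in xy_{18}$. Then $xy_{10},\dots,xy_{17}$ all lie in $J$.

*Step 1.* Choose middle entries $a\in xy_{11}$ and $b\in xz_{16}$. Since $a\in J$, $a>u$, and $a$ is not low, we have $a\in xz_9\cup xz_{11}$. Therefore
$$\min z<xy_{10}<a<b<xz_{17}<v.$$
So $b$ lies in one of $yz_2,yz_4,yz_6,yz_8$. As it is not low, $b\in yz_2$. Consequently,
$$\text{every entry of }y\text{ between }\min z\text{ and }b\text{ lies in }yz_1.\tag{3}$$
In particular, $xy_{10}\subseteq yz_1$.

*Step 2.* Let $p$ be the heaviest entry of $yz_5$. We have $p>b>a$ and
$$xy_{14}\prec xy_{12}\prec xy_{10}\preceq yz_1\prec yz_5.$$
Hence $p\in xy_{16}\cup xy_{18}$.

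Choose a middle entry $c\in xy_{16}$. Since $\min z<c<v$ and $c$ is not low, $c\in yz_7\cup yz_9$. Choose any $d\in yz_6$. Then
$$xy_{15}<p<d<c<xy_{17}<\max z.$$

*Step 3.* We have $b<d$, and $x$ has entries between $d$ and $\max z$. So $d$, like $b$, lies in $xz_{16}$. In particular, no entry of $x$ lies between $b$ and $d$. It follows that
$$xy_{15}<b\qquad\text{and}\qquad xy_{17}\subseteq xz_{17}.$$

*Step 4.* By (3) and Step 3, both $xy_{10}$ and $xy_{14}$ lie in $yz_1$. So no entry of $z$ lies between $\min xy_{10}$ and $\max xy_{14}$. Since $xz_{12}>a>xy_{10}$, we get
$$xy_{14}<xz_{12}<xz_{13}<b<c.$$
As $c\in xy_{16}$, this gives $xz_{13}\subseteq xy_{15}$. Therefore
$$xz_{13}\preceq xy_{15}\prec xy_{17}\preceq xz_{17}\prec xz_{13},$$
which is impossible. ∎
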